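\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{On liftings with controlled jump and the weak density of smooth maps in fractional Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $0<s<1$ we determine the exponents for which smooth maps are sequentially weakly dense in $W^{s,p}(M;N)$ for every closed target $N$. When $sp=1$, and in particular in $H^{1/2}$, weak density holds with a linear energy bound and with no assumption on $\pi_1(N)$. The proof builds liftings to the universal cover whose jumps are controlled in measure and up to conjugacy, with no control of their amplitude. When $sp$ is an integer with $2\le sp<\dim M$, we show that weak density can fail, for every $s\in(0,1)$.
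\end{abstract}

\noindent{\bf AMS (MOS) subject classification:} 46E35, 58D15, 46T10, 49J45.

\section{Introduction}

We study the approximation by smooth maps in fractional Sobolev spaces of maps between manifolds. Let $M$ be a compact connected Riemannian manifold of dimension $m\ge2$, possibly with boundary, and let $N\subset\R^\nu$ be a closed connected submanifold. For $0<s<1$ and $1\le p<+\infty$, the space $W^{s,p}(M;N)$ consists of the measurable maps $u\colon M\to N$ for which
\[
E_{s,p}(u;M):=\int_M\int_M\frac{|u(x)-u(y)|^p}{\dist(x,y)^{m+sp}}\dd x\dd y
\]
is finite. The corresponding relaxed energy is
\[
\overline E_{s,p}(u):=\inf\Big\{\liminf_{j\to+\infty}E_{s,p}(u_j;M)\colon u_j\in C^\infty(M;N),\ u_j\to u\text{ a.e.}\Big\}.
\]
For $p>1$, it is finite exactly when $u$ is the weak limit of a sequence of smooth $N$-valued maps. The \emph{weak density problem} asks whether this is so for every $u$. In the fractional setting it was studied by Brezis and Mironescu \cite{BM15}. On a ball, their results answer it unless $sp$ is an integer smaller than $m$. We prove the following two theorems.

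\begin{theorem}[Weak density for $sp=1$]\label{thm1}
Let $1<p<+\infty$ and $s=1/p$. There is a constant $C=C(M,N,p)$ such that every $u\in W^{s,p}(M;N)$ is the a.e.\ limit of null-homotopic maps $u_j\in C^\infty(M;N)$ with
\[
E_{s,p}(u_j;M)\le C\,E_{s,p}(u;M)\qquad\forall j.
\]
\end{theorem}

\begin{theorem}[Failure of weak density for $sp>1$]\label{thm2}
Let $0<s<1$ and $1<sp<m$. Let $n:=\lfloor sp\rfloor+1$, and let $N$ be the connected sum of two $n$-dimensional tori. Then there is $u\in W^{s,p}(M;N)$ with $\overline E_{s,p}(u)=+\infty$.
\end{theorem}

On a ball, smooth maps are strongly dense if $sp<1$ or $sp\ge m$ \cite{BM15}. The two theorems therefore give a complete list of exponents.

\begin{cor}[Classification]\label{cor}
Let $M$ be the closed unit ball of $\R^m$, $0<s<1$ and $1\le p<+\infty$. Then $C^\infty(M;N)$ is sequentially weakly dense in $W^{s,p}(M;N)$ for every closed connected $N$ if and only if $sp\le1$ or $sp\ge m$.
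\end{cor}

These statements compare with earlier work as follows.
\begin{itemize}
\item[(i)] For $s=1$, weak density holds if $p$ is an integer and $N$ is $(p-1)$-connected \cite{Haj}; for $W^{1,1}$ and arbitrary targets see also \cite{Hang,Pak}. In the fractional case, Rivi\`ere \cite{Riv} proved it in $H^{1/2}(\mathbb S^2;\mathbb S^1)$, and the theory for $N=\mathbb S^1$ is presented in \cite{BMbook}. Other targets were treated with Cartesian currents in \cite{GM,Mucci}, under topological assumptions which, for $H^{1/2}$, include the commutativity of $\pi_1(N)$. To our knowledge, Theorem \ref{thm1} for general $N$ was open for every $p$, including $p=2$.
\item[(ii)] For non-integer $sp$, the failure of weak density has a topological cause and is well known \cite{Bet91,BM15}. The new part of Theorem \ref{thm2} is the case $sp\in\{2,\dots,m-1\}$. Bethuel \cite{Bet20} found the first analytical obstruction, in $W^{1,3}(B^4;\mathbb S^2)$. Detaille and Van Schaftingen \cite{DVS} then gave counterexamples for all integers $sp\ge2$, under the restriction $s\ge1$. We use their periodic singular map, with a different proof of the lower bound which works for all $s\in(0,1)$.
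\end{itemize}

\noindent{\bf The example of a vortex.}
Let $M$ be the unit disc and $u(x)=\gamma(x/|x|)$, where $\gamma$ is a smooth non-contractible loop in $N$. Then $u\in W^{s,p}$ for $sp<2$. The map $u$ has a lifting to the universal cover which is continuous away from a radius and jumps across it by the class of $\gamma$. One can remove the singularity by inserting along this radius a wall of width $\delta$, in which the map runs through the missing loop. The energy of the wall scales like $\delta^{1-sp}$, so it stays bounded when $sp=1$ and blows up when $sp>1$.

With many vortices the cuts overlap. If $\pi_1(N)$ is not abelian, one is then led to insert loops such as $a^kba^{-k}$, whose length is unbounded as $k\to+\infty$. For $sp=1$, however, their cost is bounded independently of $k$ (Lemma \ref{lem:loop}).

\medskip
\noindent{\bf Main challenges of the proofs.}
We borrow the leading idea from Bellettini, Marziani and Scala \cite{BMS}. In their study of Ambrosio--Tortorelli functionals for $\mathbb S^1$-valued maps, the recovery sequence is obtained by modifying the map along the jump set of a lifting. The price is the measure of that set, whatever the amplitude of the jump. Accordingly, they work with liftings which need not have bounded variation, unlike those of \cite{CO}.

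We carry this principle over to $W^{1/p,p}$. There is no phase field here; its role is taken by the vanishing capacity of points on the line. The price of a jump then becomes a conjugation invariant norm on $\pi_1(N)$. Decompositions of a single critical Sobolev map up to free homotopy are due to Van Schaftingen \cite{VS}. What we need is a coherent choice of such decompositions along a whole jump set, and Theorem \ref{thm:lift} provides it. Its proof uses the dyadic lifting scheme introduced in \cite{BBM00} for $sp<1$. The walls are then inserted, as in the dipole construction of \cite{BCL}, in disjoint diamond-shaped regions. Thus non-commuting walls never have to cross.

For $sp>1$, liftings of converging maps are compact up to lattice translations, as in \cite{BMS}. Now, however, one translation serves the whole domain (Theorem \ref{thm:comp}). In Theorem \ref{thm2} this produces maps into $\R^n$ which avoid a lattice of balls and yet are close to the identity in measure. We obtain a logarithmic lower bound for their energy by truncating the displacement at many scales, a device from the lower semicontinuity theory of polyconvex integrals \cite{CDM,DMS}. We combine it with the use of averages on a half-space, as in the degree estimates of \cite{BBM05}.

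\medskip
\noindent{\bf Further directions and open problems.}

\smallskip
\noindent\emph{The relaxed energy.} For $sp=1$ we only show that $\overline E_{s,p}$ is comparable to $E_{s,p}$. By analogy with \cite{BMS}, one expects their difference to be given by a minimum problem over liftings.

\smallskip
\noindent\emph{Particular targets.} For an integer $sp\ge2$ we do not characterize the targets for which weak density holds. For instance, our argument does not decide the case $N=\mathbb S^2$, $sp=3$.

\medskip
\noindent{\bf Content of the paper.}
Section \ref{sec:prel} fixes the notation. Section \ref{sec:lift} estimates the cost of a jump and states two results on liftings, which are proved in Section \ref{sec:proofs}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:weak}.

\section{Notation and preliminaries}\label{sec:prel}

We use the following conventions:
\begin{itemize}
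\item[-] $C,c>0$ are constants which may depend on the exponents, the dimensions, the manifolds and, unless otherwise stated, the domains, but never on the maps;
\item[-] $E(f;A)=E_{s,p}(f;A)$ is defined as above, with $m$ replaced by the dimension of $A$;
\item[-] $\Delta_hf:=f(\cdot+h)-f$, and $\lambda Q$ is the cube concentric with $Q$ and $\lambda$ times larger;
\item[-] $\Pi_N$ is the nearest point projection onto $N$, which is smooth near $N$.
\end{itemize}

\subsection{Fractional Sobolev functions}

For $f\colon\R^d\to\R^\nu$ we have $E(f;\R^d)=\int\|\Delta_hf\|_p^p\,|h|^{-d-sp}\dd h$.

\begin{lemma}[\textbf{Elementary estimates}]\label{lem:el}
Let $0<s<1<p<+\infty$.
\begin{itemize}
\item[(a)] If $1\le q\le p$ and $q>sp$, then $E(f;\R^d)\le C\|f\|_\infty^{p-q}\|f\|_{W^{1,q}}^q$.
\item[(b)] If the sets $\{f_i\ne0\}$ are pairwise disjoint, then $E(\sum_if_i;\R^d)\le2^{p-1}\sum_iE(f_i;\R^d)$.
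\item[(c)] If $b_1,\dots,b_d$ is a basis of $\R^d$, then
\[
E(f;\R^d)\le C\sum_{i=1}^d\int_\R\|\Delta_{\tau b_i}f\|_p^p\,|\tau|^{-1-sp}\dd\tau.
\]
\item[(d)] If $l\ge1$ and $\mu$ is a measure on $\R^d$ with $\mu(B_r)\le C_0r^l$ for all $r>0$, then
\[
\int\|\Delta_hf\|_p^p\,|h|^{-l-sp}\dd\mu(h)\le CC_0\,E(f;\R^d).
\]
\item[(e)] If $A$ is bounded and open, $f_A$ is the mean of $f$ on $A$ and $\chi\in C_c^\infty(A)$, then $E(\chi(f-f_A);\R^d)\le C_\chi E(f;A)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) use $|\Delta_hf|^p\le(2\|f\|_\infty)^{p-q}|\Delta_hf|^q$ and $\|\Delta_hf\|_q\le C\min\{1,|h|\}\|f\|_{W^{1,q}}$. For (b), at most two of the differences $f_i(x)-f_i(y)$ are nonzero. For (c), write $h=\sum h_ib_i$, use $\|\Delta_hf\|_p\le\sum\|\Delta_{h_ib_i}f\|_p$, and integrate the kernel in the remaining variables.

For (d), averaging $\|\Delta_hf\|_p\le\|\Delta_\xi f\|_p+\|\Delta_{h-\xi}f\|_p$ over $|\xi|<|h|$ gives
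\[
\|\Delta_hf\|_p^p\le C|h|^{-d}\int_{|\xi|<2|h|}\|\Delta_\xi f\|_p^p\dd\xi .
\]
We conclude by Fubini's theorem, since $\int_{|h|>|\xi|/2}|h|^{-d-l-sp}\dd\mu\le CC_0|\xi|^{-d-sp}$. Finally, (e) follows from the product rule for differences and from $\|f-f_A\|^p_{L^p(A)}\le CE(f;A)$, which is a consequence of Jensen's inequality.
\end{proof}

We also use three classical facts. On a cube $Q$, the embedding $W^{s,p}(Q)\subset L^p(Q)$ is compact \cite{DPV}. If $sp\ge1$, integer-valued functions in $W^{s,p}(Q)$ are constant \cite[Appendix B]{BBM00}. If $1/p<\sigma<1$ and $w$ is continuous on an interval $I$, Morrey's inequality \cite{DPV} reads
\begin{equation}\label{morrey}
(\osc_Iw)^p\le C|I|^{\sigma p-1}E_{\sigma,p}(w;I),
\end{equation}
with $C$ independent of $I$.

\subsection{Liftings of $N$-valued maps}

Let $\varpi\colon\widetilde N\to N$ be the universal covering. A \emph{lifting} of $u$ is a map $\varphi$ with $\varpi\circ\varphi=u$. For $a,b\in N$ we fix a minimizing geodesic $[a,b]$, in such a way that $[b,a]$ is its reverse. Its length is at most $C|a-b|$. Paths are concatenated from left to right.

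A Lipschitz loop is called \emph{short} if its length is at most four times the intrinsic diameter of $N$. For $g\in\pi_1(N,a)$, let $\|g\|$ be the least number of factors needed to write $g$ as a product of classes $c\cdot\sigma\cdot c^{-1}$, where $\sigma$ is a short loop and $c$ is any path from $a$ to its base point. This number is finite, because short loops at $a$ generate $\pi_1(N,a)$. It vanishes only for $g=1$. Moreover,
\begin{equation}\label{norm}
\|gg'\|\le\|g\|+\|g'\|,\qquad\|c\cdot g\cdot c^{-1}\|=\|g\|
\end{equation}
for every path $c$ ending at $a$.

We regard the torus $\T^n$ as a subset of $\mathbb C^n$, and denote its covering map by
\[
\ee\colon\R^n\to\T^n,\qquad\ee(y):=(e^{2\pi iy_1},\dots,e^{2\pi iy_n}).
\]

\section{On liftings with controlled jump}\label{sec:lift}

\subsection{The cost of a jump}

When $sp=1$, the energy $E(\cdot\,;\R)$ is invariant under translations and dilations of the line. The next lemma explains the choice of the norm $\|\cdot\|$.

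\begin{lemma}[\textbf{Loops of small energy}]\label{lem:loop}
Let $sp=1$, $a\in N$ and $g\in\pi_1(N,a)$. There is a Lipschitz map $\gamma\colon\R\to N$, equal to $a$ outside $(-1,0)$, which represents $g$ and satisfies $E(\gamma;\R)\le C\|g\|$.
\end{lemma}

\begin{proof}
For $\Lambda\ge1$ let $\zeta(x):=\min\{1,\Lambda^{-1}\log^+(1/|x|)\}$. This function is even and Lipschitz, vanishes outside $(-1,1)$, and equals $1$ on $[-\delta,\delta]$, where $\delta:=e^{-\Lambda}$. Put $x=e^{-\tau}$ and $y=e^{-\tau-h}$. Then $|\zeta(x)-\zeta(y)|\le|h|/\Lambda$, and this difference vanishes unless $\tau$ lies in an interval of length $\Lambda+|h|$. Hence
\[
E(\zeta;\R)\le4E(\zeta;(0,+\infty))\le\Lambda^{-p}\int_\R\frac{|h|^p(\Lambda+|h|)}{\sinh^2(h/2)}\dd h\le C\Lambda^{1-p}.
\]

Consider one factor $c\cdot\sigma\cdot c^{-1}$. We may take $c\colon[0,1]\to N$ Lipschitz. Parametrize $\sigma$ with constant speed on $[-1,1]$, and extend it to $\R$ by its base point $c(1)$. Then $E(\sigma;\R)\le C$ by Lemma \ref{lem:el}(a). The map
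\[
x\mapsto c(\zeta(x))+\sigma(x/\delta)-c(1)
\]
equals $\sigma(x/\delta)$ for $|x|\le\delta$ and $c(\zeta(x))$ otherwise. So it is $N$-valued, equals $a$ outside $(-1,1)$, and represents the given factor. Its energy is at most $C\,{\rm Lip}(c)^p\Lambda^{1-p}+C$. Choosing $\Lambda$ large, we make this smaller than a constant which does not depend on $c$.

Finally, place rescaled copies of these maps, one for each of the $\|g\|$ factors, in consecutive disjoint subintervals of $(-1,0)$, and apply Lemma \ref{lem:el}(b).
\end{proof}

\subsection{Main results on sequences of liftings}\label{sec:main}

Let $d\ge2$, let $\Om\subset\R^d$ be bounded and open, and let $\cD_0$ be a nonempty family of closed unit cubes of the integer grid contained in $\Om$. Denote by $\cD_j$ the family of their dyadic subcubes of side $2^{-j}$, and by $\cF_j$ the family of $(d-1)$-dimensional faces shared by two cubes of $\cD_j$. The two cubes containing $F\in\cF_j$ are called $Q_F^-$ and $Q_F^+$, in increasing order of the coordinate normal to $F$.

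Let $sp=1$ and $u\in W^{s,p}(\Om;N)$. For $Q\in\cD_j$, let $Q^*$ be the union of the cubes of $\cD_j$ contained in $5Q$, and set
\[
\omega_Q:=\frac1{|Q^*|^2}\int_{Q^*}\int_{Q^*}|u(x)-u(y)|^p\dd x\dd y.
\]
Among the values of $u$ on $Q$ we can choose $a_Q\in N$ such that
\[
\int_Q|u-a_Q|^p\dd x\le\frac1{|Q|}\int_Q\int_Q|u(x)-u(y)|^p\dd x\dd y.
\]
By the triangle inequality, whenever $Q\in\cD_j$ and $R,R'\in\cD_j\cup\cD_{j+1}$ are contained in $Q^*$,
\begin{equation}\label{near}
|a_R-a_{R'}|^p+\frac1{|R|}\int_R|u-a_{R'}|^p\dd x\le C\omega_Q.
\end{equation}
The sets $Q^*$, $Q\in\cD_j$, have bounded overlap and diameter at most $C2^{-j}$. The sum of $2^{j(d+1)}$ over the indices $j$ with $|x-y|\le C2^{-j}$ is at most $C|x-y|^{-d-1}$. Therefore
\begin{equation}\label{sum}
\sum_{j\ge0}2^{-j(d-1)}\sum_{Q\in\cD_j}\omega_Q\le CE(u;\Om).
\end{equation}

A lifting of the piecewise constant map $\sum_{Q\in\cD_j}a_Q\chi_Q$ is obtained by choosing points $\tilde a_Q\in\varpi^{-1}(a_Q)$. For $F\in\cF_j$ write $a_F^\pm:=a_{Q_F^\pm}$ and $\tilde a_F^\pm:=\tilde a_{Q_F^\pm}$. The \emph{topological jump} of the lifting across $F$ is the unique class $g_F\in\pi_1(N,a_F^-)$ such that
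\begin{equation}\label{jump}
g_F\cdot[a_F^-,a_F^+]\ \text{ lifts to a path from }\tilde a_F^-\text{ to }\tilde a_F^+.
\end{equation}

\begin{theorem}[\textbf{Liftings with controlled jump}]\label{thm:lift}
Let $sp=1$. The points $\tilde a_Q$ can be chosen so that
\[
J_j:=\sum_{F\in\cF_j}\|g_F\|\,\cH^{d-1}(F)\le CE(u;\Om)\qquad\forall j\ge0.
\]
\end{theorem}

In particular, the faces with $g_F\ne1$ have bounded total area. Nothing is asserted about the distance between $\tilde a_F^-$ and $\tilde a_F^+$.

For the second result, let $Q\subset\R^n$ be an open cube, and for $\varphi\colon Q\to\R^n$ set
\[
E^\flat(\varphi;Q):=\int_Q\int_Q\frac{\min\{|\varphi(x)-\varphi(y)|,1\}^p}{|x-y|^{n+sp}}\dd x\dd y.
\]

\begin{theorem}[\textbf{Compactness}]\label{thm:comp}
Let $sp>1$.
\begin{itemize}
\item[(a)] Every Lipschitz map $\varphi\colon Q\to\R^n$ satisfies $E^\flat(\varphi;Q)\le CE(\ee\circ\varphi;Q)$, with $C$ independent of $Q$.
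\item[(b)] Let $\varphi\in W^{s,p}(Q;\R^n)$, and let $\varphi_j\colon Q\to\R^n$ be Lipschitz maps such that $\ee\circ\varphi_j\to\ee\circ\varphi$ a.e.\ and $\sup_jE(\ee\circ\varphi_j;Q)<+\infty$. Then there are $\kappa_j\in\Z^n$ such that $\varphi_j-\kappa_j\to\varphi$ in measure.
\end{itemize}
\end{theorem}

Part (a) is a consequence of the reverse oscillation inequality of Mironescu and Van Schaftingen \cite{MVS}. We include its short proof.

\section{Proofs of Theorems \ref{thm:lift} and \ref{thm:comp}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:lift}}

A closed polygon made of at most four minimizing geodesics is a short loop. There is $\eps_0>0$, depending only on $N$, such that this polygon is contractible if its vertices have mutual distances at most $\eps_0$. We call $Q\in\cD_j$ \emph{bad} if two of the points $a_R,a_{R'}$ in \eqref{near} are at distance larger than $\eps_0$. Then $\omega_Q\ge c$ for bad cubes, and \eqref{sum} gives
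\begin{equation}\label{bad}
\sum_{j\ge0}2^{-j(d-1)}\,\#\{Q\in\cD_j\colon Q\text{ is bad}\}\le CE(u;\Om).
\end{equation}

\noindent\textbf{Base case $j=0$.}
Fix $Q_0\in\cD_0$ and any $\tilde a_{Q_0}\in\varpi^{-1}(a_{Q_0})$. For $Q\in\cD_0$, let $\tilde a_Q$ be the endpoint of the lift of $[a_{Q_0},a_Q]$ starting at $\tilde a_{Q_0}$. For $F\in\cF_0$, the class $g_F$ is that of the geodesic triangle with vertices $a_F^-,a_{Q_0},a_F^+$. Hence $\|g_F\|\le1$.

Since $\Om$ is bounded, $|a_Q-a_{Q'}|^p\le CE(u;\Om)$ for all $Q,Q'\in\cD_0$. So all these triangles are contractible if $E(u;\Om)\le c$. Whether or not this is the case, $J_0\le CE(u;\Om)$.

\medskip
\noindent\textbf{Iterative case $j\leadsto j+1$.}
If $R\in\cD_{j+1}$ has parent $Q\in\cD_j$, let $\tilde a_R$ be the endpoint of the lift of $[a_Q,a_R]$ starting at $\tilde a_Q$.

Fix $f\in\cF_{j+1}$. Write $R^\pm:=Q_f^\pm$, and let $Q^\pm$ be their parents. If $Q^-=Q^+$, set $g:=1$. Otherwise $Q^\pm=Q_F^\pm$ for the face $F\in\cF_j$ containing $f$, and we set $g:=g_F$. In both cases the path
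\[
[a_{R^-},a_{Q^-}]\cdot g\cdot[a_{Q^-},a_{Q^+}]\cdot[a_{Q^+},a_{R^+}]
\]
lifts to a path from $\tilde a_{R^-}$ to $\tilde a_{R^+}$. By \eqref{jump},
\[
g_f=\big([a_{R^-},a_{Q^-}]\cdot g\cdot[a_{Q^-},a_{R^-}]\big)\cdot\sigma_f,
\]
where $\sigma_f$ is the geodesic quadrilateral with vertices $a_{R^-},a_{Q^-},a_{Q^+},a_{R^+}$. The four cubes lie in $(Q^-)^*$, so $\sigma_f$ is contractible unless $Q^-$ is bad. By \eqref{norm}, $\|g_f\|\le\|g\|$ if $Q^-$ is not bad, and $\|g_f\|\le\|g\|+1$ in any case.

The faces $f$ contained in a given $F$ have total area $\cH^{d-1}(F)$. Moreover, a given cube occurs as $Q^-$ for at most $d2^d$ faces $f$. Thus
\[
J_{j+1}\le J_j+C2^{-j(d-1)}\,\#\{Q\in\cD_j\colon Q\text{ is bad}\}.
\]

\noindent\textbf{Conclusion.} Sum these inequalities and use \eqref{bad}.
\qed

\subsection{Proof of Theorem \ref{thm:comp}}

\noindent\textit{Step 1: proof of (a).}
Let $w:=\ee\circ\varphi$ and $x,y\in Q$. By continuity, the segment $I$ from $x$ to $y$ contains a point $z$ with $|\varphi(z)-\varphi(x)|=\min\{|\varphi(y)-\varphi(x)|,1/2\}$. Since $|\ee(a)-\ee(b)|\ge4|a-b|$ when $|a-b|\le1/2$, we get
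\[
\min\{|\varphi(x)-\varphi(y)|,1\}\le\osc_Iw.
\]
Fix $\sigma\in(1/p,s)$ and a line $\mathfrak l$ meeting $Q$. Apply \eqref{morrey} to each segment $I\subset\mathfrak l\cap Q$, multiply by $|I|^{-1-sp}$, and integrate over the endpoints of $I$. For $\xi<\eta$ we have
\[
\int_{x<\xi}\int_{y>\eta}(y-x)^{-2-(s-\sigma)p}\dd y\dd x=C(\eta-\xi)^{-(s-\sigma)p}.
\]
Hence Fubini's theorem gives
\[
\int_{\mathfrak l\cap Q}\int_{\mathfrak l\cap Q}\frac{\min\{|\varphi(x)-\varphi(y)|,1\}^p}{|x-y|^{1+sp}}\dd x\dd y\le CE(w;\mathfrak l\cap Q).
\]
Integrating over all lines, that is, using polar coordinates for $y-x$, we obtain (a).

\medskip
\noindent\textit{Step 2: proof of (b).}
Let $\psi_j:=\varphi_j-\varphi$. By (a), $E^\flat(\psi_j;Q)$ is bounded. Let $k_j(x)\in\Z^n$ be a measurable choice of a lattice point nearest to $\psi_j(x)$, so that $\psi_j-k_j\to0$ a.e. As in \cite{BMS}, let $\kappa_j$ be a value of $k_j$ whose level set has the largest measure. It suffices to show that $|\{k_j\ne\kappa_j\}|\to0$.

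Suppose instead that $|\{k_j\ne\kappa_j\}|\ge\theta|Q|$ along a subsequence, with $0<\theta\le1/3$. Then there are sets $A_j\subset\Z^n$ such that
\[
\theta|Q|\le|\{k_j\in A_j\}|\le(1-\theta)|Q|.
\]
Indeed, take $A_j=\{\kappa_j\}$ if its level set has measure at least $\theta|Q|$. Otherwise, add values one at a time until the measure first reaches $\theta|Q|$.

The functions $f_j:=\min\{1,\dist(\psi_j,A_j)\}$ satisfy $E(f_j;Q)\le E^\flat(\psi_j;Q)$, and $f_j-\chi_{\{k_j\notin A_j\}}\to0$ a.e. By compactness, a subsequence converges in $L^p$ to a nonconstant characteristic function in $W^{s,p}(Q)$. This is impossible because $sp>1$.
\qed

\section{Weak approximation of $N$-valued maps}\label{sec:weak}

\subsection{Some approximation results for $sp=1$}

Consider the grid of cubes of side $\ell$ in $\R^d$, $d\ge2$, and let $\Sigma$ be its $(d-2)$-skeleton. Let $F$ be a face with centre $z_F$, normal to the coordinate vector $e_F$. Write $x=x'+\tau e_F$, with $x'$ in the hyperplane of $F$, and let $\delta_F(x')$ be the distance from $x'$ to the complement of $F$ in that hyperplane. The \emph{diamond} of $F$ and its transversal coordinate are
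\[
D_F:=\{|\tau|<\delta_F(x')\},\qquad t_F(x):=\frac{\tau}{\delta_F(x')}\in(-1,1).
\]
Thus $D_F$ is the double pyramid over $F$ whose apices are the centres of the two adjacent cubes. The diamonds are pairwise disjoint and cover almost all of $\R^d$.

Let $G$ be the dual graph, that is, the union of the segments joining the centres $z_Q$ of cubes which share a face. Define
\[
V(x):=z_F+\tfrac\ell2\,t_F(x)\,e_F\in G\qquad\text{for }x\in D_F.
\]
At points of $\partial D_F\setminus\Sigma$, the map $V$ tends to the centre of the cube containing the point. Moreover, $\dist(x,\Sigma)\le\sqrt2\,\delta_F(x')$ on $D_F$. So $V$ extends to a locally Lipschitz map on $\R^d\setminus\Sigma$, and
\begin{equation}\label{V}
|V(x)-x|\le C\ell,\qquad|\nabla V(x)|\le\frac{C\ell}{\dist(x,\Sigma)}.
\end{equation}
In particular $V\in W^{1,q}_{\rm loc}(\R^d;\R^d)$ for every $q<2$.

\begin{lemma}[\textbf{Energy of a wall}]\label{lem:wall}
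Let $sp=1$, and let $h\colon\R\to\R^\nu$ be Lipschitz and zero outside $(-1,1)$. Let $w:=h\circ t_F$ in $D_F$ and $w:=0$ elsewhere. Then $E(w;\R^d)\le C\ell^{d-1}E(h;\R)$.
\end{lemma}

\begin{proof}
We may assume that $F\subset\{x_d=0\}$. We apply Lemma \ref{lem:el}(c) with $b_i=e_d+e_i/2$ for $i<d$ and $b_d=e_d$. It is enough to show that, for $y\in\{x_d=0\}$, the function $\tau\mapsto w(y+\tau b_i)$ vanishes if $\delta_0:=\delta_F(y)=0$, and has energy at most $81E(h;\R)$ otherwise.

Along this line, $\delta_F$ is a $\frac12$-Lipschitz function $\delta(\tau)$ with $\delta(0)=\delta_0$. If $\delta_0=0$, the line misses $D_F$. If $\delta_0>0$, it meets $D_F$ in the interval $\{|\tau|<\delta(\tau)\}$, on which $\frac23\delta_0\le\delta\le2\delta_0$. The function $\vartheta(\tau):=\tau/\delta(\tau)$ maps this interval onto $(-1,1)$, and
\[
\vartheta'=\frac{1-\vartheta\delta'}{\delta}\in\Big[\frac1{4\delta_0},\frac9{4\delta_0}\Big]\qquad\text{a.e.}
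\]
Extend $\vartheta$ continuously to $\R$ with slope $1/\delta_0$. Then $w(y+\tau b_i)=h(\vartheta(\tau))$ for all $\tau$, and a change of variables gives $E(h\circ\vartheta;\R)\le81E(h;\R)$.
\end{proof}

\begin{prop}[\textbf{Local approximation}]\label{prop:local}
Let $sp=1$, $d\ge2$, and let $\Om'\subset\subset\Om\subset\R^d$ be bounded open sets. For every $u\in W^{s,p}(\Om;N)$ there are smooth null-homotopic maps $v_j\colon\Om'\to N$ such that
\[
v_j\to u\ \text{ in }L^p(\Om'),\qquad E(v_j;\Om')\le CE(u;\Om).
\]
\end{prop}

\begin{proof}
We may assume that $E(u;\Om)>0$. After a dilation, the unit cubes of the integer grid contained in $\Om$ cover a neighbourhood of $\overline{\Om''}$, for some open set $\Om''\supset\supset\Om'$. We take them as $\cD_0$, and use the notation of Section \ref{sec:main} and the lifting given by Theorem \ref{thm:lift}. Let $j$ be so large that $\cD_j$ contains all cubes of side $\ell:=2^{-j}$ of the grid within distance $10\sqrt d\,\ell$ of $\Om''$.

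\medskip
\noindent\textit{Step 1: insertion of the walls.}
For $F\in\cF_j$ define a Lipschitz path $\gamma_F\colon[-1,1]\to N$ as follows. On $[-1,0]$ it is the loop given by Lemma \ref{lem:loop} for the class $g_F$. On $[0,1]$ it is the geodesic $[a_F^-,a_F^+]$, with constant speed.

Let $G_j\subset G$ be the finite graph formed by the edges dual to the faces in $\cF_j$. Define
\[
\Gamma\colon G_j\to N,\quad\Gamma(z_F+\tfrac\ell2te_F):=\gamma_F(t),\qquad v:=\Gamma\circ V\ \text{ in }\Om''.
\]
By \eqref{jump}, $\Gamma$ has a continuous lifting which takes the value $\tilde a_Q$ at each vertex $z_Q$. Since $G_j$ is a graph and $\widetilde N$ is simply connected, $\Gamma$ is null-homotopic.

\medskip
\noindent\textit{Step 2: energy estimate.}
We claim that
\begin{equation}\label{claim}
E(v;\Om')+\ell^{-1}\|v-u\|^p_{L^p(\Om')}\le CE(u;\Om).
\end{equation}
For $|t|\le1$ set $h_F(t):=\gamma_F(t)-\frac{1-t}2a_F^--\frac{1+t}2a_F^+$, and extend $h_F$ by zero. Let $w_F$ be the corresponding function in Lemma \ref{lem:wall}. Then
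\[
v=\bar u+\sum_{F\in\cF_j}w_F\ \text{ a.e.\ in }\Om',\qquad\bar u:=\sum_{Q\in\cD_j}a_Q\theta_Q,\qquad\theta_Q:=\Big(1-\frac{|V-z_Q|}\ell\Big)_+.
\]

The function $h_F$ is the sum of two terms. One is the inserted loop minus $a_F^-$. The other vanishes outside $(-1,1)$ and has Lipschitz constant at most $C|a_F^+-a_F^-|$. By Lemma \ref{lem:loop} and \eqref{near},
\[
E(h_F;\R)+\|h_F\|_\infty^p\le C\big(\|g_F\|+\omega_{Q_F^-}\big).
\]
The diamonds are disjoint. So Lemma \ref{lem:el}(b), Lemma \ref{lem:wall}, Theorem \ref{thm:lift} and \eqref{sum} give
\begin{equation}\label{walls}
E\Big(\sum_Fw_F;\R^d\Big)+\ell^{-1}\Big\|\sum_Fw_F\Big\|_p^p\le C\ell^{d-1}\sum_F\big(\|g_F\|+\omega_{Q_F^-}\big)\le CE(u;\Om).
\end{equation}

We turn to $\bar u$. The functions $\theta_Q$ form a partition of unity near $\Om'$, and $\theta_Q$ is supported in $2Q$. They are rescaled translates of a single bounded function in $W^{1,q}(\R^d)$, $1<q<\min\{2,p\}$. By Lemma \ref{lem:el}(a) and scaling, $E(\theta_Q;\R^d)\le C\ell^{d-1}$. By \eqref{near} and \eqref{sum},
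\begin{equation}\label{ubar}
\|\bar u-u\|^p_{L^p(\Om')}\le C\ell^d\sum_Q\omega_Q\le C\ell\,E(u;\Om).
\end{equation}
If $x\in Q\cap\Om'$ and $|x-y|<\ell$, then
\[
\bar u(x)-\bar u(y)=\sum_{R\subset5Q}(a_R-a_Q)\big(\theta_R(x)-\theta_R(y)\big).
\]
So the pairs with $|x-y|<\ell$ contribute at most $C\ell^{d-1}\sum_Q\omega_Q\le CE(u;\Om)$ to $E(\bar u;\Om')$. By the triangle inequality, the other pairs contribute at most
\[
CE(u;\Om)+C\ell^{-1}\|\bar u-u\|^p_{L^p(\Om')}.
\]
Together with \eqref{walls} and \eqref{ubar}, this proves \eqref{claim}.

\medskip
\noindent\textit{Step 3: removal of the singular set.}
In this step $j$ is fixed, and constants may depend on $\Gamma$. Let $K$ be a closed cube containing $G_j$ and $\Om''$. Being null-homotopic, $\Gamma$ extends to a continuous map $K\to N$, by the homotopy extension property.

It also has a Lipschitz extension $\overline\Gamma\colon K\to N$. To see this, approximate the continuous extension uniformly by a smooth map $\Gamma_1$. Extend the Lipschitz map $\Gamma-\Gamma_1$ from $G_j$ to a uniformly small Lipschitz map $\Gamma_2\colon K\to\R^\nu$, and set $\overline\Gamma:=\Pi_N(\Gamma_1+\Gamma_2)$.

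Let $\eta\colon[0,+\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Define
\[
V_\eps(x):=V(x)+\eta\Big(\frac{\dist(x,\Sigma)}\eps\Big)\big(x-V(x)\big),\qquad v^\eps:=\overline\Gamma\circ V_\eps\ \text{ in }\Om''.
\]
By \eqref{V}, $v^\eps$ is Lipschitz with constant $O(1/\eps)$. It is null-homotopic, since it factors through $K$. It coincides with $v$ outside the $2\eps$-neighbourhood of $\Sigma$, whose measure in $\Om''$ is $O(\eps^2)$. Hence $v^\eps\to v$ in $W^{1,q}(\Om'')$ for $1<q<\min\{2,p\}$. Lemma \ref{lem:el}(a), applied after multiplication by a cut-off function, gives $E(v^\eps-v;\Om')\to0$.

Finally, mollify $v^\eps$ and compose with $\Pi_N$. The resulting smooth maps converge to $v^\eps$ locally uniformly and in $W^{1,q}_{\rm loc}(\Om'')$. So they converge in $W^{s,p}(\Om')$, and they are eventually homotopic to $v^\eps$ on $\Om'$. We take as $v_j$ one of these maps satisfying
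\[
E(v_j-v;\Om')+\ell^{-1}\|v_j-v\|^p_{L^p(\Om')}\le E(u;\Om),
\]
and conclude by \eqref{claim}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

If $M$ has a boundary, we extend $u$ by reflection to the double of $M$. This multiplies the energy by at most a constant. So we may assume that $M$ is closed, and that it is embedded in some $\R^d$ with $d>m$.

Let $r>0$ be small, and let $\Om'$ and $\Om$ be the neighbourhoods of $M$ of radii $2r$ and $3r$. The nearest point projection $\Pi_M$ is smooth near $\overline\Om$. The maps $h_a(x):=\Pi_M(x+a)$, $|a|<r$, are uniformly bi-Lipschitz diffeomorphisms of $M$.

Set $U:=u\circ\Pi_M$. The fibres of $\Pi_M$ in $\Om$ are flat $(d-m)$-dimensional discs, and $|x-y|\ge c|\Pi_M(x)-\Pi_M(y)|$. Integrating the kernel $|x-y|^{-d-1}$ over the fibres gives $E(U;\Om)\le CE(u;M)$. Let $v_j$ be the maps given by Proposition \ref{prop:local} for $U$.

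By Lemma \ref{lem:el}(e), there are functions $f_j$ on $\R^d$ such that $f_j-v_j$ is constant on the $r$-neighbourhood of $M$, and $E(f_j;\R^d)\le CE(u;M)$. For each $x\in M$ we apply Lemma \ref{lem:el}(d) to the measure $\cH^m$ restricted to $M-x$. This yields
\[
\int_{B_r}E\big(v_j(\cdot+a);M\big)\dd a\le C\int_M\int_M\frac{\|\Delta_{y-x}f_j\|_p^p}{|x-y|^{m+1}}\dd y\dd x\le CE(u;M).
\]
Moreover,
\[
\int_{B_r}\|v_j(\cdot+a)-u\circ h_a\|^p_{L^p(M)}\dd a\le C\|v_j-U\|^p_{L^p(\Om')}\to0.
\]
Choose $a_j\in B_r$ at which both integrands are at most three times their averages. The maps
\[
u_j(x):=v_j\big(h_{a_j}^{-1}(x)+a_j\big)
\]
are smooth and null-homotopic, converge to $u$ in $L^p(M)$, and satisfy $E(u_j;M)\le CE(u;M)$. A subsequence converges a.e.
\qed

\subsection{Proof of Theorem \ref{thm2}}

Let $k:=\lfloor sp\rfloor=n-1$ and $X:=(\frac12,\dots,\frac12)+\Z^n$. The set
\[
Y:=\ee\big(\{y\in\R^n\colon\dist(y,X)\ge1/4\}\big)
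\]
is a torus with a ball removed, and $N$ is its double. The inclusion $\iota\colon Y\to N$ and the folding map $\Psi\colon N\to Y$ are Lipschitz, and $\Psi\circ\iota$ is the identity.

Following \cite{DVS}, on the unit cube centred at $z\in X$ we set
\[
P(x):=z+\frac{x-z}{2|x-z|_\infty}.
\]
Then $P$ retracts $\R^n\setminus X$ onto the set of points with at least one integer coordinate, and $\ee\circ P$ takes values in $Y$. We have $|P(x)-x|\le\sqrt n$ and $|\nabla P|\le C/\dist(\cdot,X)$. Fix $q$ with $sp<q<\min\{n,p\}$. Then $P\in W^{1,q}_{\rm loc}$, and hence $P\in W^{s,p}_{\rm loc}$ by Lemma \ref{lem:el}(a).

\begin{prop}[\textbf{Logarithmic lower bound}]\label{prop:log}
There are $c,L_0>0$, depending only on $n,s,p$, with the following property. Let $L\ge L_0$ and $Q:=(0,L)^n$. Let $\varphi_j\colon Q\to\R^n$ be Lipschitz maps such that $\dist(\varphi_j,X)\ge1/4$ and $\ee\circ\varphi_j\to\ee\circ P$ a.e. Then
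\[
\liminf_{j\to+\infty}E(\ee\circ\varphi_j;Q)\ge cL^n\log L.
\]
\end{prop}

\begin{proof}
All constants in this proof are independent of $L$. Passing to a subsequence, we may assume that the energies converge to their lower limit and that this limit is finite. By Theorem \ref{thm:comp}(b), after subtracting lattice vectors, $\varphi_j\to P$ in measure.

Let $\rho\in C_c^\infty(B_1)$ be a probability density. Set $Q':=(1,L-1)^n$ and $t_0:=1/\log L\le1$. For $x\in\overline{Q'}$ and $0<t\le t_0$, let $\mu_{x,t}$ be the measure with density $y\mapsto t^{-n}\rho((x-y)/t)$. For all large $j$, the map $\varphi:=\varphi_j$ satisfies
\begin{equation}\label{top}
\mu_{x,t_0}(\{|\varphi-P|>1\})\le1/2\qquad\forall x\in\overline{Q'}.
\end{equation}
We fix such a $j$, and prove that $E(\ee\circ\varphi;Q)\ge cL^n\log L$.

\medskip
\noindent\textit{Step 1: an extension of the lifting.}
Define
\[
b(x,t):=\int\!\!\int\min\{|\varphi(y)-\varphi(z)|,1\}^p\dd\mu_{x,t}(y)\dd\mu_{x,t}(z).
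\]
This function is smooth, and $|\nabla b|\le C/t$. Since $\varphi$ is Lipschitz, $b\to0$ uniformly as $t\to0$. By Fubini's theorem and Theorem \ref{thm:comp}(a),
\begin{equation}\label{b}
\int_0^{t_0}\int_{Q'}\frac{b(x,t)}{t^{1+sp}}\dd x\dd t\le CE^\flat(\varphi;Q)\le CE(\ee\circ\varphi;Q).
\end{equation}

We do not control the large values of $\varphi$, so we replace its averages by a smooth substitute for the median. Define $\Phi(x,t)\in\R^n$ by the equations
\begin{equation}\label{median}
\int\arctan\big(\varphi^i(y)-\Phi^i(x,t)\big)\dd\mu_{x,t}(y)=0,\qquad i=1,\dots,n.
\end{equation}
The left-hand side has negative derivative with respect to $\Phi^i$ and changes sign. So $\Phi$ is well defined, and it is smooth by the implicit function theorem.

We claim that there is $\delta=\delta(n,p)>0$ such that
\begin{equation}\label{bulk}
\mu_{x,t}\big(\{|\varphi-\Phi(x,t)|\le1/10\}\big)\ge3/4\qquad\text{whenever }b(x,t)\le\delta.
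\end{equation}
Let $\eps:=(20\sqrt n+10)^{-1}$. If $b(x,t)\le\delta$, Chebyshev's inequality gives a point $a\in\R^n$ with $\mu_{x,t}(\{|\varphi-a|>\eps\})\le\delta\eps^{-p}$. Choose $\delta$ so that $\delta\eps^{-p}\le\frac14$ and $\frac\pi2\delta\eps^{-p}<\frac34\arctan\eps$. The integral in \eqref{median} is then negative when $\Phi^i$ is replaced by $a^i+2\eps$, and positive when it is replaced by $a^i-2\eps$. Hence $|\Phi(x,t)-a|\le2\eps\sqrt n$, and \eqref{bulk} follows.

On $\{b\le\delta\}$, the derivative of the integral in \eqref{median} with respect to $\Phi^i$ is at most $-1/2$, by \eqref{bulk}. Its derivatives in $x$ and $t$ are bounded by $C/t$. Also, $\Phi$ is within $1/10$ of a value of $\varphi$. Thus
\begin{equation}\label{good}
|\nabla\Phi|\le C/t\quad\text{and}\quad\dist(\Phi,X)>1/8\qquad\text{on }\{b\le\delta\}.
\end{equation}
Finally, if $b(x,t_0)\le\delta$, then \eqref{top} and \eqref{bulk} give $y\in B_{t_0}(x)$ with $|\varphi(y)-P(y)|\le1$ and $|\varphi(y)-\Phi(x,t_0)|\le1/10$. Therefore
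\begin{equation}\label{topclose}
|\Phi(x,t_0)-x|\le\sqrt n+3\qquad\text{whenever }b(x,t_0)\le\delta.
\end{equation}

\medskip
\noindent\textit{Step 2: truncation at one scale.}
Fix a smooth function $\beta\colon\R^n\to[0,1]$, supported in
\[
[L/4,3L/4]^n\cap\{\dist(\cdot,X)\le1/8\},
\]
such that $\int\beta\dd y\ge cL^n$. For $\sqrt n+3\le r\le L/8$, let $T_r(z):=z\min\{1,r/|z|\}$, and set
\[
H(x,t):=x+T_r\big(\Phi(x,t)-x\big),\qquad\alpha:=H^*(\beta\dd y^1\wedge\dots\wedge{\rm d}y^n).
\]
The map $H$ is locally Lipschitz and $|H-x|\le r$. So $\alpha$ vanishes for $x$ near $\partial Q'$.

Let $\eta:=\eta_0(b)$, where $\eta_0$ is smooth, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,+\infty)$. Then $|\nabla\eta|\le C/t$, and $\nabla\eta=0$ outside the set
\[
B:=\{(x,t)\in Q'\times(0,t_0)\colon\delta/2\le b(x,t)\le\delta\}.
\]
Choose $t_1\in(0,t_0)$ so small that $\eta(\cdot,t_1)\equiv1$. Since $\alpha$ is the pull-back of a form of top degree, it is closed, and Stokes' theorem gives
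\begin{equation}\label{stokes}
\Big|\int_{Q'\times\{t_1\}}\alpha-\int_{Q'\times\{t_0\}}\eta\,\alpha\Big|=\Big|\int_{Q'\times(t_1,t_0)}{\rm d}\eta\wedge\alpha\Big|.
\end{equation}
To justify this for the Lipschitz map $H$, mollify $T_r$ and use the weak$^*$ continuity of minors.

The map $H(\cdot,t_1)$ has degree one at each point of the support of $\beta$, because $|H-x|\le r$. So the first integral in \eqref{stokes} equals $\int\beta\dd y$.

Write $D:=|\Phi(x,t)-x|$. On $\{b\le\delta,\ D\le r\}$ we have $H=\Phi$, so $\beta(H)=0$ by \eqref{good}, and $\alpha=0$. By \eqref{topclose}, the second integral in \eqref{stokes} vanishes.

On $\{b\le\delta,\ D>r\}$, the differential $\nabla T_r(\Phi-x)$ has rank $n-1=k$ and norm $r/D$. Hence $\nabla H$ is the sum of a bounded matrix and a matrix of rank at most $k$ and norm at most $Cr/(tD)$. Expanding the minors of order $n$, we find
\[
|\alpha|\le C\Big(1+\frac{r^k}{t^kD^k}\Big).
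\]
For $t\le t_0\le1$ we have $t^{-1}\le t_0t^{-1-sp}$ and $t^{-1-k}\le t^{-1-sp}$. So \eqref{stokes} yields
\begin{equation}\label{onescale}
cL^n\le\int_B\Big(t_0+\frac{r^k}{D^k}\chi_{\{D>r\}}\Big)\frac{{\rm d}x\dd t}{t^{1+sp}}.
\end{equation}

\medskip
\noindent\textit{Step 3: summation over the scales.}
The set $B$ and the function $D$ do not depend on $r$. We sum \eqref{onescale} over the powers $r$ of $2$ in $[\sqrt n+3,L/8]$. For large $L$, their number lies between $c\log L$ and $C\log L$. At each point, the sum of $(r/D)^k$ over those $r$ which are smaller than $D$ is at most $2$. Since $t_0\log L=1$ and $b\ge\delta/2$ on $B$, we obtain from \eqref{b}
\[
cL^n\log L\le\int_B\frac{{\rm d}x\dd t}{t^{1+sp}}\le CE(\ee\circ\varphi;Q).\qedhere
\]
\end{proof}

We now construct the map in Theorem \ref{thm2}, by superposing rescaled blocks in the manner of \cite{MoVS}.

\medskip
\noindent\textit{Step 1: a block.}
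For an integer $L\ge L_0$ define $f_L\colon\R^n\to\R^n$ by
\[
f_L^i(x):=\min\big\{1,(2-|x|_\infty/L)_+\big\}\,(L-|x_i|)_+,\qquad i=1,\dots,n.
\]
This map is Lipschitz, uniformly in $L$, and vanishes outside $[-2L,2L]^n$. On each of the $2^n$ coordinate subcubes of $[-L,L]^n$ it is an isometry onto $[0,L]^n$. On $(-L,0)^n$ it is a translation. Outside $[-L,L]^n$, one of its components is zero, so that $P\circ f_L=f_L$ there.

Set $u_L:=\iota\circ\ee\circ P\circ f_L$ and $a_0:=\iota(\ee(0))$. Then $u_L=a_0$ outside $[-2L,2L]^n$, and $\|u_L-a_0\|^q_{W^{1,q}}\le CL^n$. By Lemma \ref{lem:el}(a),
\begin{equation}\label{block}
E(u_L;\R^n)\le CL^n.
\end{equation}
Suppose that smooth $N$-valued maps $v_j$ on $[-L,0]^n$ converge a.e.\ to $u_L$. The Lipschitz maps $\Psi\circ v_j$ take values in $Y$ and have Lipschitz liftings to $\R^n$. After a translation of the cube, these liftings satisfy the assumptions of Proposition \ref{prop:log}. Since $\Psi$ is Lipschitz,
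\begin{equation}\label{blocklow}
\liminf_{j\to+\infty}E(v_j;(-L,0)^n)\ge cL^n\log L.
\end{equation}

\medskip
\noindent\textit{Step 2: superposition.}
Choose integers $L_i\ge L_0$ with $\log L_i\ge4^i$, and define $\lambda_i>0$ by
\[
\lambda_i^{n-sp}L_i^n=2^{-i}.
\]
Since $0<n-sp\le1<sp$, we have $\lambda_iL_i\le1/L_i$. Increasing the $L_i$ if necessary, we find pairwise disjoint cubes $x_i+\lambda_i[-2L_i,2L_i]^n$ in $B_{1/2}\subset\R^n$.

Let $u_0(x):=u_{L_i}((x-x_i)/\lambda_i)$ in the $i$-th cube, and $u_0:=a_0$ elsewhere. By scaling, \eqref{block} and Lemma \ref{lem:el}(b),
\[
E(u_0;\R^n)\le C\sum_i2^{-i}<+\infty.
\]
If smooth maps $v_j\colon B_1\to N$ converge a.e.\ to $u_0$, then \eqref{blocklow} gives, for every $i$,
\[
\liminf_{j\to+\infty}E(v_j;B_1)\ge c\lambda_i^{n-sp}L_i^n\log L_i\ge c2^i.
\]
Hence $E(v_j;B_1)\to+\infty$.

\medskip
\noindent\textit{Step 3: general domains.}
Since $sp<m$, we have $n\le m$. If $m=n$, we transplant $u_0$ to a coordinate ball of $M$ and extend it by $a_0$, and the proof is complete.

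If $m>n$, embed $\overline{B_2}\times\mathbb S^{m-n}$ smoothly in the interior of $M$, where $B_2\subset\R^n$. Set $u(x,\xi):=u_0(x)$ on this set, and $u:=a_0$ elsewhere. Integrating the kernel in the spherical variables shows that $u\in W^{s,p}(M;N)$.

Suppose that $u_j\in C^\infty(M;N)$ converge a.e.\ to $u$ with bounded energy. Work in a product chart $B_2\times B_2'$, with $B_2'\subset\R^{m-n}$. Apply Lemma \ref{lem:el}(e), and then Lemma \ref{lem:el}(d) with the Lebesgue measure on $\R^n\times\{0\}$. We get
\[
\int_{B_1'}E\big(u_j(\cdot,\xi);B_1\big)\dd\xi\le CE(u_j;M).
\]
By the theorems of Fatou and Fubini, there is $\xi$ such that $u_j(\cdot,\xi)\to u_0$ a.e.\ and $\liminf_jE(u_j(\cdot,\xi);B_1)<+\infty$. This contradicts Step 2. Hence $\overline E_{s,p}(u)=+\infty$.
\qed

\begin{thebibliography}{99}
\small

\bibitem{BMS} G. Bellettini, R. Marziani, R. Scala, \emph{On jump minimizing liftings for $\mathbb S^1$-valued maps and connections with Ambrosio-Tortorelli-type $\Gamma$-limits}, arXiv:2505.08731 (2025).

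\bibitem{Bet91} F. Bethuel, \emph{The approximation problem for Sobolev maps between two manifolds}, Acta Math. 167 (1991).

\bibitem{Bet20} F. Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. 219 (2020).

\bibitem{BBM00} J. Bourgain, H. Brezis, P. Mironescu, \emph{Lifting in Sobolev spaces}, J. Anal. Math. 80 (2000).

\bibitem{BBM05} J. Bourgain, H. Brezis, P. Mironescu, \emph{Lifting, degree, and distributional Jacobian revisited}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{BCL} H. Brezis, J.-M. Coron, E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986).

\bibitem{BM15} H. Brezis, P. Mironescu, \emph{Density in $W^{s,p}(\Omega;N)$}, J. Funct. Anal. 269 (2015).

\bibitem{BMbook} H. Brezis, P. Mironescu, \emph{Sobolev Maps to the Circle}, Birkh\"auser, 2021.

\bibitem{CO} G. Canevari, G. Orlandi, \emph{Lifting for manifold-valued maps of bounded variation}, J. Funct. Anal. 278 (2020).

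\bibitem{CDM} P. Celada, G. Dal Maso, \emph{Further remarks on the lower semicontinuity of polyconvex integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).

\bibitem{DMS} G. Dal Maso, C. Sbordone, \emph{Weak lower semicontinuity of polyconvex integrals: a borderline case}, Math. Z. 218 (1995).

\bibitem{DVS} A. Detaille, J. Van Schaftingen, \emph{Analytical obstructions to the weak approximation of Sobolev mappings into manifolds}, arXiv preprint (2024).

\bibitem{DPV} E. Di Nezza, G. Palatucci, E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012).

\bibitem{GM} M. Giaquinta, D. Mucci, \emph{On sequences of maps into a manifold with equibounded $W^{1/2}$-energies}, J. Funct. Anal. 225 (2005).

\bibitem{Haj} P. Haj\l asz, \emph{Approximation of Sobolev mappings}, Nonlinear Anal. 22 (1994).

\bibitem{Hang} F. Hang, \emph{Density problems for $W^{1,1}(M,N)$}, Comm. Pure Appl. Math. 55 (2002).

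\bibitem{MVS} P. Mironescu, J. Van Schaftingen, \emph{Lifting in compact covering spaces for fractional Sobolev mappings}, Anal. PDE 14 (2021).

\bibitem{MoVS} A. Monteil, J. Van Schaftingen, \emph{Uniform boundedness principles for Sobolev maps into manifolds}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{Mucci} D. Mucci, \emph{On sequences of maps with finite energies in trace spaces between manifolds}, Adv. Calc. Var. 5 (2012).

\bibitem{Pak} M. R. Pakzad, \emph{Weak density of smooth ma&#8203;ps in $W^{1,1}(M,N)$ for non-abelian $\pi_1(N)$}, Ann. Global Anal. Geom. 23 (2003).

\bibitem{Riv} T. Rivi\`ere, \emph{Dense subsets of $H^{1/2}(S^2,S^1)$}, Ann. Global Anal. Geom. 18 (2000).

\bibitem{VS} J. Van Schaftingen, \emph{Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps}, Adv. Nonlinear Anal. 9 (2020).

\end{thebibliography}

\end{document}
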